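\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{cons}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\RB}{\mathbb{R}}
\newcommand{\CB}{\mathbb{C}}
\newcommand{\ZB}{\mathbb{Z}}
\newcommand{\PB}{\mathbb{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\bT}{{}^{b}\tau}
\newcommand{\WO}{\underline{WO}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
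\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{Independent variation of the secondary classes\\ of foliations in a stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the converse of Heitsch's rigidity theorem for smooth foliations of codimension $q$ in all degrees up to $32q/15-8$. In these degrees all variable classes of the Vey basis are linearly independent, and they take arbitrary independent real values on closed foliated manifolds. The foliations are flat bundles built from actions of semisimple groups on manifolds with corners. We compute their secondary classes as logarithmic Chern numbers of projective varieties.
\end{abstract}

\section{Introduction}

Secondary characteristic classes of foliations have been constructed in the de Rham cohomology of the underlying manifold \cite{bott,bh,kt}, in the cohomology of the holonomy groupoid \cite{cm,mac} and in cyclic cohomology \cite{connes}. None of these constructions tells us which of the classes are nonzero. In this paper we settle that question, in a range of degrees growing linearly with the codimension, for all those classes which are able to move under deformation.

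A smooth foliation of codimension $q$ on a manifold $W$ has a characteristic map $H^{*}(\WO_{q})\to H^{*}(W;\RB)$, where $\WO_{q}$ is the truncated Weil algebra. These maps factor through a universal one, with values in the cohomology of Haefliger's classifying space $B\Gamma_{q}$. Vey's basis for $H^{*}(\WO_{q})$ consists of Pontryagin monomials and of secondary monomials $h_{i}h_{I}c_{J}$, where $i<\min I$ and $i+|J|\geq q+1$. Heitsch \cite{heitsch1} proved that the monomials with $i+|J|>q+1$ are constant in smooth families of foliations, and these are called \emph{rigid}. The monomials with $i+|J|=q+1$ are called \emph{variable}. They include all the generalised Godbillon-Vey classes $h_{1}h_{I}c_{J}$.

Two questions go back to the beginning of the subject: is the universal map injective, and do the variable classes really vary independently? Thurston \cite{thurston} answered both for $q=1$, and Rasmussen \cite{rasmussen} for $q=2$. In higher codimension, locally homogeneous foliations detect certain families of classes \cite{kt,yamato,baker}. Heitsch \cite{heitsch2} made many classes vary by deforming actions of products of special linear groups on spheres, and Hurder \cite{hurder1,hurder4} obtained further classes by homotopy theory. Injectivity was announced by Fuks \cite{fuks}, but to our knowledge no complete proof has appeared. Accounts of what is known can be found in \cite{hurder2,hurder3}.

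The main difficulty lies in the factor $h_{I}$. We know of no earlier construction, in any codimension $q\geq3$, which makes all of the classes $h_{1}h_{3}c_{J}$ vary independently. Let us call $\max I$ the \emph{height} of $h_{i}h_{I}c_{J}$, with the convention that the height is $1$ if $I$ is empty. Our main result is the following.

\begin{thm}\label{main}
Let $M\geq1$ be odd and let $q\geq 15M+53$. Fix a degree $d$, and let $\alpha_{1},\dots,\alpha_{v}$ be all the variable monomials in $\WO_{q}$ of degree $d$ and height at most $M$. Then $\alpha_{1},\dots,\alpha_{v}$ vary independently. In particular they are linearly independent in $H^{d}(B\Gamma_{q};\RB)$, and they define a surjection
\[
H_{d}(B\Gamma_{q};\ZB)\rightarrow\RB^{v}.
\]
\end{thm}

Independent variation is made precise in Definition \ref{vary}. No restriction is placed on $i$ or on $J$. Since the degree of a variable monomial bounds its height, we find that Heitsch's rigidity theorem is sharp in a stable range.

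\begin{cor}\label{converse}
Let $d\leq 32q/15-8$. Then all the variable monomials of degree $d$ vary independently. Consequently a class in $H^{d}(\WO_{q})$ is constant in every smooth family of foliations if and only if it is a linear combination of rigid and Pontryagin monomials.
\end{cor}

Much greater heights are allowed if the parts of $J$ are not too large.

\begin{thm}\label{second}
Let $M\geq1$ be odd and let $q\geq M+2\ell+2$. In each degree, the variable monomials $h_{i}h_{I}c_{J}$ of height at most $M$, for which $i$ and all parts of $J$ are at most $\ell$, vary independently.
\end{thm}

The proportion of partitions of $q$ having a part greater than $\sqrt{q}\log q$ tends to zero \cite{el}. Theorem \ref{second} therefore covers $h_{1}h_{I}c_{J}$ for almost every $J$, up to height $q-2\sqrt{q}\log q-2$.

Section \ref{sc1} collects the background that we need. In Section \ref{sc2} we associate, to an action on a $(q+1)$-manifold with corners, a smooth action on a closed $q$-manifold. When the original action is algebraic, we express the resulting secondary classes through logarithmic Chern numbers. In Section \ref{sc3} we apply this to twisted products of balls, whose twisting exponents are the parameters of our families. The theorems are thereby reduced to a statement about ideals in a polynomial ring, which is proved in Section \ref{sc4}.

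Several ingredients are borrowed. Flattening an action along a boundary is a device of Muller and Tsuboi \cite{tsuboi}; see also \cite{parkhe}. The passage to compact duals is Hirzebruch's proportionality principle \cite{hirzebruch}, which is used for homogeneous foliations in \cite{kt,aln}. Coupling Euler classes of flat bundles to a variable scaling is Heitsch's idea \cite{heitsch2}, and the boundaries of our hyperbolic balls are Yamato's examples \cite{yamato}. What we add is the use of corners, which lets these examples be multiplied and twisted by one another, and an action of $\Sp(4,\RB)$ which reaches the classes that flat bundles of even rank miss (Remark \ref{why}).

We do not solve the injectivity problem in full. Every rigid class vanishes on our examples, and the variable classes outside the ranges of Theorems \ref{main} and \ref{second} are not treated.

\section{Background}\label{sc1}

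\subsection{The truncated Weil algebra and its variable classes}

Following the notation of \cite{mac}, let $WO_{q}$ be the free graded-commutative algebra on generators $c_{1},\dots,c_{q}$ and $h_{i}$, for odd $i\leq q$, with $\deg c_{i}=2i$, $\deg h_{i}=2i-1$ and $dh_{i}=c_{i}$. For a set $I$ of odd integers and a partition $J$ we write $h_{I}$ and $c_{J}$ for the corresponding products. The \textbf{weight} of $h_{I}c_{J}$ is the sum $|J|$ of the parts of $J$, and $\WO_{q}$ is the quotient of $WO_{q}$ by the monomials of weight greater than $q$.

\begin{thm}[Vey, Heitsch; see \cite{heitsch1}]\label{vey}
A basis for $H^{*}(\WO_{q})$ is given by the Pontryagin monomials $c_{J}$, where $|J|\leq q$ and all parts of $J$ are even, together with the secondary monomials $h_{i}h_{I}c_{J}$, where $i<\min I$, the partition $J$ has no odd part less than $i$, and $|J|\leq q<i+|J|$. The Pontryagin monomials and the rigid monomials define constant cohomology classes in any smooth family of foliations.\qed
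\end{thm}

If $h_{i}h_{I}c_{J}$ is a secondary monomial, then in $WO_{q}$ we have
\begin{equation}\label{dalpha}
d(h_{i}h_{I}c_{J})=h_{I}c_{i}c_{J}+(\text{terms of weight greater than }q+1).
\end{equation}
Here $i$ is the least odd index occurring in $c_{i}c_{J}$. Distinct variable monomials therefore give rise to distinct monomials $h_{I}c_{i}c_{J}$.

\begin{defn}\label{vary}
Classes $\alpha_{1},\dots,\alpha_{v}\in H^{d}(\WO_{q})$ \textbf{vary independently} if there is a closed oriented $d$-manifold $W$, not necessarily connected, with a smooth family $(\FF_{a})_{a\in\RB^{N}}$ of codimension $q$ foliations, such that
\[
\RB^{N}\ni a\mapsto\bigg(\int_{W}\alpha_{1}(\FF_{a}),\dots,\int_{W}\alpha_{v}(\FF_{a})\bigg)\in\RB^{v}
\]
is a submersion at some point.
\end{defn}

For such classes the image of $H_{d}(B\Gamma_{q};\ZB)$ in $\RB^{v}$ is a subgroup with nonempty interior, and hence is all of $\RB^{v}$.

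\subsection{Foliated vector bundles}

Let $(W,\FF)$ be a foliated manifold of codimension $n$. We allow $W$ to have corners, provided that its faces are unions of leaves. Let $\II$ be the differential ideal of forms which vanish along the leaves. Then $\II^{n+1}=0$, and $\II^{n}$ restricts to zero on every boundary face. The cohomology of $\Omega^{*}(W)/\II$ is the \textbf{leafwise cohomology}.

A \textbf{foliated vector bundle} is a vector bundle $E\to W$ with a flat partial connection along the leaves, and a \textbf{Bott connection} is any connection $\nabla$ extending this partial connection. The curvature $R$ of a Bott connection has entries in $\II$, as does the difference of two Bott connections. Given a Euclidean metric on $E$, let $\omega$ be the self-adjoint $1$-form for which $\nabla-\omega$ is a metric connection, and let $R_{u}$ be the curvature of $\nabla-(1-u)\omega$. We put
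\[
c_{i}(E):=\Tr(R^{i})\in\II^{i},\hspace{7mm}h_{i}(E):=i\int_{0}^{1}\Tr(\omega R_{u}^{i-1})\,du .
\]
Then $dh_{i}(E)=c_{i}(E)$ for odd $i$. These forms are unchanged when a trivial line bundle is added to $E$, and when $E$ is the normal bundle of $\FF$ they define the characteristic map.

\begin{lemma}\label{numbers}
Suppose that $W$ is compact and oriented. Let $P$ be a polynomial of weight $n$ in the $c_{i}$, and let $\eta$ be a form with $d\eta\in\II$. Then $\int_{W}\eta\wedge P(E)$ depends on $\eta$ only through its leafwise cohomology class, and can be computed with any Bott connection on $E\otimes\CB$.
\end{lemma}

\begin{proof}
The form $P(E)$ is closed and lies in $\II^{n}$. Adding an element of $\II$ to $\eta$ does not change the integrand. Adding $d\zeta$ changes the integral by $\int_{\partial W}\zeta\wedge P(E)=0$. By the transgression formula, a change of Bott connection changes $P(E)$ by $d\zeta$ with $\zeta\in\II^{n}$. Since $d\eta\wedge\zeta=0$ and $\zeta$ vanishes on the boundary, we have $\int_{W}\eta\wedge d\zeta=0$.
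\end{proof}

\begin{lemma}\label{leafwise}
Let $i\geq3$ be odd. The leafwise class of $h_{i}(E)$ is independent of the metric, is additive in short exact sequences of foliated bundles, and is unchanged when $E$ is tensored with a foliated line bundle. It vanishes if $E^{*}\cong E\otimes L$ for a foliated line bundle $L$, and in particular if $E$ has rank at most two.
\end{lemma}

\begin{proof}
A family of flat partial connections parametrised by $u\in[0,1]$ defines, on the product of each leaf with $[0,1]$, a connection whose curvature is divisible by $du$. For any metric, $h_{i}$ is then closed on these products, so its leafwise class does not depend on $u$. This proves independence of the metric. It also proves additivity, since we may split an exact sequence smoothly and scale the off-diagonal part of the partial connection to zero.

Along the leaves $R_{u}=(u^{2}-1)\omega^{2}$, so that $h_{i}(E)$ is a fixed nonzero multiple of $\Tr(\omega^{2i-1})$. This form changes sign under duality. It is unchanged when a scalar $1$-form is added to $\omega$, because $\Tr(\omega^{2i-2})=0$. The remaining claims follow.
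\end{proof}

\subsection{Flat bundles over locally symmetric spaces}\label{flat}

From now on $G$ is a connected real form of a connected complex semisimple group $G_{\CB}$. We let $K$ be a maximal compact subgroup of $G$, and $G_{c}\subset G_{\CB}$ a compact real form containing $K$. By \cite{borel} there is a torsion-free cocompact lattice $\Lambda\subset G$, and we put $Y:=\Lambda\backslash G/K$.

Let $T$ be a $G$-manifold. The fibres of the map $G\times_{K}T\to T$, $[g,p]\mapsto gp$, descend to a foliation of $\Lambda\backslash G\times_{K}T$ which makes it a flat bundle over $Y$. By a \textbf{cycle} we mean a closed oriented manifold $Z$ with a smooth map to $Y$. Cycles span $H_{*}(Y;\RB)$ by Thom's theorem \cite{thom}. We write $Z_{T}$ for the pullback of our flat bundle to $Z$. It is foliated in codimension $\dim T$, and as a manifold it depends only on the action of $K$ on $T$.

Every $G$-equivariant vector bundle $E\to T$ induces a foliated bundle on $Z_{T}$, for which we use the same letter. For $\xi\in\mathfrak{g}$ let $\xi_{T}$ be the corresponding vector field on $T$, and let $\mathcal{L}_{\xi}$ be the Lie derivative on sections of $E$. Choose a $K$-invariant connection $\nabla$ on $E\to T$, let $\theta$ be the left Maurer-Cartan form of $G$, and consider the connection
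\begin{equation}\label{bottconn}
\nabla^{\flat}:=d_{G}+\nabla+\mu(\theta),\hspace{7mm}\mu(\xi):=\nabla_{\xi_{T}}-\mathcal{L}_{\xi},
\end{equation}
on $G\times E\to G\times T$. Along the leafwise vector $(\xi,-\xi_{T})$ it acts as $\xi-\mathcal{L}_{\xi}$, so it descends to a $G$-invariant Bott connection over $G\times_{K}T$.

The $G$-invariant complex forms on $G\times_{K}T$ are the $K$-basic elements of $\Lambda^{*}\mathfrak{g}_{\CB}^{*}\otimes\Omega^{*}(T)$. So too are the $G_{c}$-invariant complex forms on $G_{c}\times_{K}T$, and we identify the two algebras. When $T$ is a point the invariant forms are parallel, hence harmonic, and the identification gives an injection
\begin{equation}\label{dual}
H^{*}(G_{c}/K;\CB)\hookrightarrow H^{*}(Y;\CB).
\end{equation}
We will use one classical computation \cite{kt}. If $G=\SL(m,\RB)$ with $m$ even, and $V$ is its standard representation, then $H^{*}(\SU(m)/\SO(m);\CB)$ has the basis
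\begin{equation}\label{borelclasses}
h_{I}(V),\quad h_{I}(V)\,e(V),\hspace{7mm}I\subset\{3,5,\dots,m-1\},
\end{equation}
where $e$ denotes the Euler class.

\section{Secondary classes of boundaries}\label{sc2}

Throughout this section $T$ is a compact oriented $G$-manifold with corners, of dimension $n$. We assume that its boundary hypersurfaces have $K$-invariant defining functions $t_{1},\dots,t_{r}\colon T\to[0,1/e)$ and compatible $K$-invariant collars. Near a point at which exactly the $t_{i}$ with $i\in A$ vanish, we then have product coordinates $(x,t_{A})$. Such data will be evident in all of our examples.

The vector fields tangent to every face are the sections of Melrose's \textbf{$b$-tangent bundle} $\bT$ of $T$ \cite{melrose}. It is $G$-equivariant, and has the local frame $\partial_{x},\,t_{i}\partial_{t_{i}}$.

\subsection{Flattening the boundary}

The boundary of $T$ is not a smooth $G$-manifold. Our first task is to replace it by one.

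\begin{cons}\label{flatten}
Define smooth functions on $\RB$ by
\[
\psi(s):=\exp(-e^{1/s}),\hspace{7mm}\nu(s):=s^{2}e^{-1/s}
\]
for $s>0$, and by $\psi(s)=\nu(s)=0$ for $s\leq0$. They satisfy $\psi=\nu\psi'$. Put
\[
T^{+}:=\{(p,s)\in T\times\RB^{r}:t_{i}(p)=\psi(s_{i})\text{ for all }i\}.
\]
The coordinates $(x,s_{A})$ make $T^{+}$ an $n$-manifold without boundary. The projection $\pi\colon T^{+}\to T$ is smooth, and maps the region where all $s_{i}>0$ diffeomorphically onto the interior of $T$.

Write $t_{i}(gp)=\lambda_{i}(g,p)\,t_{i}(p)$, with $\lambda_{i}$ smooth and positive. We let $G$ act on $T^{+}$ by $g(p,s):=(gp,s')$, where $s_{i}'=s_{i}$ if $s_{i}\leq0$. If $s_{i}>0$ then necessarily
\[
s_{i}'=\frac{s_{i}}{1+s_{i}\log\big(1-e^{-1/s_{i}}\log\lambda_{i}(g,p)\big)},
\]
which agrees with $s_{i}$ to infinite order at $s_{i}=0$. The action is therefore smooth, and it depends smoothly on any parameters in the action on $T$.

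The function $\rho:=\sum_{i}\nu(-s_{i})$ on $T^{+}$ is proper and $G$-invariant. The invariant vector field $\sum_{i}\nu(-s_{i})\partial_{s_{i}}$ is transverse to its positive level sets. Thus
\[
S:=\rho^{-1}(1)
\]
is a closed $G$-manifold of dimension $n-1$, which bounds $T':=\rho^{-1}[0,1]$. We call $S$ the \textbf{flattened boundary} of $T$.
\end{cons}

\begin{prop}\label{boundary}
Let $n=q+1$, let $h_{i}h_{I}c_{J}$ be a secondary monomial in $\WO_{q}$ of degree $d$, and let $Z$ be a cycle of dimension $d-q$. Then
\[
\int_{Z_{S}}h_{i}h_{I}c_{J}=\int_{Z_{T}}h_{I}(\bT)\wedge(c_{i}c_{J})(\bT).
\]
In particular the left hand side vanishes if the monomial is rigid.
\end{prop}

\begin{proof}
Let $\tau^{+}$ be the tangent bundle of $T^{+}$. Along $S$ it is equivariantly the sum of the tangent bundle of $S$ and a trivial line. Choose a Bott connection and a metric on $\tau^{+}$ over $Z_{T'}$ which respect this sum over $Z_{S}$. Stokes' theorem and Equation \eqref{dalpha} give
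\[
\int_{Z_{S}}h_{i}h_{I}c_{J}=\int_{Z_{T'}}(h_{I}c_{i}c_{J})(\tau^{+}).
\]
On the other hand, $\pi$ is singular wherever some $s_{i}\leq0$. Pulling back a Bott connection and a metric therefore gives
\[
\int_{Z_{T}}(h_{I}c_{i}c_{J})(\bT)=\int_{Z_{T'}}(h_{I}c_{i}c_{J})(\pi^{*}\bT).
\]
By Lemmas \ref{numbers} and \ref{leafwise}, the two integrals over $Z_{T'}$ depend only on the isomorphism classes of the equivariant bundles $\tau^{+}$ and $\pi^{*}\bT$. We will show that the first bundle is a limit of bundles isomorphic to the second.

Let $\chi\geq0$ be a smooth function which equals $1$ for $s\leq\delta$ and vanishes for $s\geq2\delta$, with $\delta>0$ small enough that the sets $\{s_{i}\leq2\delta\}$ lie over the collars. For $\epsilon>0$ put $\nu_{\epsilon}:=\nu+\epsilon\chi$ and $f_{i}:=\nu_{\epsilon}(s_{i})^{-1}t_{i}\partial_{t_{i}}$. The formulae
\[
\partial_{x}\mapsto\partial_{x},\hspace{7mm}f_{i}\mapsto\partial_{s_{i}}
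\]
define a $K$-equivariant isomorphism $\pi^{*}\bT\to\tau^{+}$, which is $(d\pi)^{-1}$ away from the collars. Use it to transport the action of $G$ from $\pi^{*}\bT$ to $\tau^{+}$. If $\xi_{T}=u\,\partial_{x}+\sum_{j}v_{j}t_{j}\partial_{t_{j}}$, then in $\pi^{*}\bT$ we have
\begin{align*}
\mathcal{L}_{\xi}\partial_{x}&=-(\partial_{x}u)\,\partial_{x}-\sum_{j}(\partial_{x}v_{j})\,\nu_{\epsilon}(s_{j})f_{j},\\
\mathcal{L}_{\xi}f_{i}&=-\frac{\psi}{\nu_{\epsilon}}(s_{i})\Big((\partial_{t_{i}}u)\,\partial_{x}+\sum_{j}(\partial_{t_{i}}v_{j})\,\nu_{\epsilon}(s_{j})f_{j}\Big)-v_{i}\,\frac{\nu\nu_{\epsilon}'}{\nu_{\epsilon}}(s_{i})\,f_{i}.
\end{align*}
We claim that, as $\epsilon\to0$,
\[
\nu_{\epsilon}\to\nu,\hspace{7mm}\psi/\nu_{\epsilon}\to\psi',\hspace{7mm}\nu\nu_{\epsilon}'/\nu_{\epsilon}\to\nu'
\]
in $C^{1}$ on compact sets. Only the last two limits need comment, and only for $0<s<\delta$. There the functions are $\psi'$ and $\nu'$ multiplied by $\nu/(\nu+\epsilon)$. This factor lies in $[0,1]$, has derivative at most $\nu'/\nu=O(s^{-2})$, and tends to $1$ in $C^{1}$ away from $s=0$. Since $\psi'$ and $\nu'$ vanish to infinite order at $0$, the claim follows.

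The limiting formulae express the brackets of $\xi_{T^{+}}=u\,\partial_{x}+\sum_{j}v_{j}\nu(s_{j})\partial_{s_{j}}$ with $\partial_{x}$ and $\partial_{s_{i}}$. Now fix a $K$-invariant connection and metric on $\tau^{+}$. The Bott connections \eqref{bottconn} of the transported actions then converge in $C^{1}$ to that of the natural action, so the forms $h_{I}c_{i}c_{J}$ converge uniformly. Their integrals do not depend on $\epsilon$, and the result follows.
\end{proof}

\subsection{Logarithmic Chern numbers}

When the action on $T$ is algebraic, the right hand side in Proposition \ref{boundary} can be computed by intersection theory.

\begin{defn}
A \textbf{model} for $T$ consists of a connected smooth projective $n$-fold $X$ with an action of $G_{\CB}$ and an invariant simple normal crossing divisor $D$, all defined over $\RB$, together with a $G$-equivariant immersion $\iota\colon T\to X(\RB)$. We require that $\iota^{-1}(D)=\partial T$, and that local equations for the components of $D$ pull back, up to sign, to defining functions for the boundary hypersurfaces.
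\end{defn}

Write $\tau_{X}:=T_{X}(-\log D)$ for the logarithmic tangent bundle of a model. Then $\iota^{*}\tau_{X}\cong\bT\otimes\CB$ equivariantly. For a polynomial $P$ of weight $n$, we let $P[X]$ be the Chern number obtained by substituting for $c_{i}$ the $i^{th}$ power sum of the Chern roots of $\tau_{X}$. We also define
\[
\Phi\colon G_{c}\times_{K}T\to X,\hspace{7mm}\Phi[g,p]:=g\,\iota(p).
\]
This map sends the boundary into $D$, so pullbacks of forms of degree at least $2n-1$ vanish on the boundary. Thus if $\Theta$ is a $2n$-form on $X$ with integral $1$, then integration over the fibre $T$ gives a class
\[
\varepsilon(T):=\bigg[\int_{T}\Phi^{*}\Theta\bigg]\in H^{n}(G_{c}/K;\CB)
\]
which does not depend on $\Theta$. Via \eqref{dual} we regard it as a class on $Y$.

\begin{prop}\label{proportional}
Suppose that $T$ has a model $(X,D)$. For every polynomial $P$ of weight $n$, every closed form $\eta$ on $Y$ and every cycle $Z$, we have
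\[
\int_{Z_{T}}\eta\wedge P(\bT)=(-2\pi\sqrt{-1})^{n}\,P[X]\int_{Z}\eta\wedge\varepsilon(T).
\]
\end{prop}

\begin{proof}
Let $\nabla^{X}$ be the Chern connection of a $G_{c}$-invariant Hermitian metric on $\tau_{X}$, and put $\mu(\xi):=\nabla^{X}_{\xi_{X}}-\mathcal{L}_{\xi}$ for $\xi\in\mathfrak{g}_{\CB}$. Evaluating on local holomorphic sections shows that $\mu$ is complex linear in $\xi$.

By Lemma \ref{numbers} we may compute the left hand side with the Bott connection \eqref{bottconn} associated to $\nabla:=\iota^{*}\nabla^{X}$. By $G_{c}$-invariance, the connection $\Phi^{*}\nabla^{X}$ is given by the same formula \eqref{bottconn}, with $\theta$ now the Maurer-Cartan form of $G_{c}$. Since $\mu$ is complex linear, the identification of Subsection \ref{flat} carries $P(\bT)$ to $\Phi^{*}P(\nabla^{X})$. This identification commutes with integration over $T$. Finally, $P(\nabla^{X})$ is a $2n$-form on $X$ with integral $(-2\pi\sqrt{-1})^{n}P[X]$.
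\end{proof}

If $D$ is smooth, let $\mathcal{A}$ be the bundle of differential operators of order at most one on $\OO(D)$. Taking symbols, and applying operators to the canonical section, give equivariant exact sequences
\begin{equation}\label{atiyah}
0\to\OO\to\mathcal{A}\to T_{X}\to0,\hspace{7mm}0\to\tau_{X}\to\mathcal{A}\to\OO(D)\to0.
\end{equation}

\subsection{Examples}

All of our foliations will be assembled from the following three examples.

\begin{ex}[Hyperbolic balls]\label{hyperbolic}
For $n\geq2$ let $G=\SO_{0}(n,1)$ act projectively on the closed unit ball $B^{n}$. A model is $X=\PB^{n}$, with $D$ the quadric $z\cdot z=0$ and with $\iota(v)=[1:\sqrt{-1}\,v]$. The space $G_{c}\times_{K}B^{n}$ is the unit tangent disc bundle of the $n$-sphere, and $\Phi(p,v)=[p+\sqrt{-1}\,v]$. On the interior this is a double covering of $X\setminus D$. Its deck transformation is the derivative of the antipodal map, which preserves the orientation of the tangent bundle. Hence $\varepsilon(B^{n})$ is a nonzero class of top degree.
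\end{ex}

\begin{ex}[Ball bundles]\label{balls}
Let $T$ have a model $(X,D)$. Let $N$ be an equivariant algebraic vector bundle of even rank on $X$, defined over $\RB$, whose real form on $T$ is oriented. We denote this real form by $N$ as well. Its radial compactification $B(N)$ is the bundle of rays in $N\oplus[0,\infty)$. A model for $B(N)$ is the bundle of lines $X':=\PB(N\oplus\OO)$, whose divisor is the union of $\PB(N)$ and the preimage of $D$. The Euler sequence gives
\begin{equation}\label{euler}
0\to N\otimes\OO(1)\to\tau_{X'}\to\tau_{X}\to0.
\end{equation}

As a form of integral $1$ on $X'$ we may take $\Theta':=U\wedge\Theta$, where $U$ is a Thom form of the complex bundle $N\subset X'$. In each open fibre, the map $\Phi'$ of $B(N)$ is the inclusion of a real vector space in its complexification. The normal bundle of this inclusion is again $N$. Integration along the fibres of $B(N)\to T$ therefore sends
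\begin{equation}\label{excess}
\Phi'^{*}\Theta'\mapsto\pm e(N)\wedge\Phi^{*}\Theta,
\end{equation}
where $e(N)$ is a closed form representing the Euler class of $G_{c}\times_{K}N$, and the sign depends only on the rank. For instance, take $T$ to be a point and $N$ the standard representation $V$ of $\SL(m,\RB)$. We obtain the \textbf{linear ball} $B(V)$, with $\varepsilon(B(V))=\pm e(V)$.
\end{ex}

\begin{ex}[Symplectic planes]\label{planes}
Let $G=\Sp(4,\RB)$ preserve the form $\Omega=\Omega_{0}\oplus(-\Omega_{0})$ on $\RB^{2}\oplus\RB^{2}$, where $\Omega_{0}$ is the area form. We take $G_{c}=G_{\CB}\cap\mathrm{U}(4)$ and $K=G\cap\mathrm{O}(4)\cong\mathrm{U}(2)$. Let $Q$ be the $4$-manifold with boundary consisting of the oriented planes in $\RB^{4}$ on which $\Omega\geq0$. A model for $Q$ is $X=\Gr_{2}(\CB^{4})$, with $D$ the smooth divisor of isotropic planes. Let $N$ be the tautological plane bundle. We claim that
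\begin{equation}\label{planesdegree}
\int_{G_{c}\times_{K}Q}e(N)\wedge\Phi^{*}\Theta=\pm1.
\end{equation}

The Pl\"ucker embedding identifies $X\setminus D$ with the affine quadric
\[
\{u+\sqrt{-1}\,v:u,v\in\RB^{5},\ |u|^{2}-|v|^{2}=1,\ u\perp v\},
\]
on which $G_{c}\cong\Spin(5)$ acts by rotations. The interior of $Q$ is the subset where $u\in\RB^{3}\oplus0$ and $v\in0\oplus\RB^{2}$, and $K$ acts on it through $\SO(3)\times\SO(2)$. For both actions the orbits are the level sets of $|v|$. Over the connected open set $\{v\neq0\}$ the map $\Phi$ is therefore a fibre bundle. Its fibre is $C/(C\cap K)$, where $C\cong\Spin(3)$ is the stabiliser in $G_{c}$ of any interior point of $Q$ with $v\neq0$.

The points of $Q$ with $v=0$ are the complex lines for $K$, so we may use the plane $\{(w,w/2):w\in\RB^{2}\}$. Its stabiliser contains the diagonal $\SU(2)$, and hence equals it. The fibre of $\Phi$ is thus $\SU(2)/\SO(2)$, and $N$ restricts on it to the Hopf bundle. Taking $\Theta$ to be supported in $\{v\neq0\}$ now gives \eqref{planesdegree}.
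\end{ex}

\section{Twisted products of balls}\label{sc3}

We now build families of actions. For the rest of the paper we fix an odd integer $M\geq1$.

\begin{cons}\label{tower}
Let $B$ be the product of one distinguished linear ball $B(V)$, with $\dim V>M$ even, and any finite number of hyperbolic balls and of linear balls $B(\RB^{2})$. Its model $X_{B}$ is a product of projective spaces. Let $L$ be the tensor product of the bundles $\OO(1)$ of some of these factors.

Next let $F_{1},\dots,F_{r}$ be manifolds, each of which is either $B(\RB^{2})$ or one of the ball bundles
\[
Q_{l}:=B\big(N\otimes(\det N)^{l}\big)\to Q,\hspace{7mm}l\in\ZB.
\]
Multiplication by positive scalars acts smoothly on each $F_{j}$, and commutes with the action of $\SL(2,\RB)$ or $\Sp(4,\RB)$.

Let $G$ be the product of the groups attached to all the factors of
\[
T:=B\times F_{1}\times\cdots\times F_{r}.
\]
A $K$-invariant trivialisation of $L$ over $B$ expresses the action on $L$ by a positive cocycle $\lambda(g,p)$, which equals $1$ for $g\in K$. For $a\in\RB^{r}$, let $T_{a}$ be the manifold $T$ with the action
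\[
g\cdot(p,y_{1},\dots,y_{r}):=\big(gp,\ \lambda(g,p)^{a_{1}}gy_{1},\dots,\lambda(g,p)^{a_{r}}gy_{r}\big).
\]
We call the family $(T_{a})$ a \textbf{tower}, and write $S_{a}$ for the flattened boundary of $T_{a}$.
\end{cons}

The action of $K$ does not depend on $a$. For each cycle $Z$, the flat bundles $Z_{S_{a}}$ therefore form a smooth family of foliations of one closed oriented manifold. When $a\in\ZB^{r}$, the manifold $T_{a}$ is an iterated ball bundle over a product of hyperbolic balls and copies of $Q$, in which the plane bundle of $F_{j}$ has been tensored with $L^{a_{j}}$. Example \ref{balls} then provides it with a model $X_{a}$.

To record the Chern numbers of these models, we use the graded ring $\HH:=\RB[b_{1},b_{2},\dots]$, with $b_{j}$ of weight $j$, and the series
\[
f(z):=1+\sum_{j\geq1}b_{j}z^{j},\hspace{7mm}\sigma(z):=f(z)^{2}=1+\sum_{j\geq1}\sigma_{j}z^{j}.
\]
Regard $c_{i}$ as the $i^{th}$ power sum. We pair the symmetric functions of weight $n$ with $\HH_{n}$ by declaring the monomial symmetric functions to be dual to the monomials $b_{J}$, so that
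\begin{equation}\label{pairing}
\Big\langle P,\prod_{j}f(z_{j})\Big\rangle=P(z_{1},z_{2},\dots).
\end{equation}
For a bundle $E$ with Chern roots $z_{j}$ we write $f(E):=\prod_{j}f(z_{j})$. A model $X$ defines an element $[X]:=\int_{X}f(\tau_{X})\in\HH_{n}$, and $P[X]=\langle P,[X]\rangle$. By \eqref{atiyah} and \eqref{euler}, the hyperbolic ball of dimension $n$ and the linear ball of dimension $m$ give respectively
\[
\beta_{n}:=[z^{n}]\,\frac{f(z)^{n+1}}{f(2z)},\hspace{7mm}w_{m}:=[z^{m}]\,f(z)^{m},
\]
where $[z^{n}]$ denotes the coefficient of $z^{n}$.

Put $\varphi(z):=f(z)/z$, and write $(\,\cdot\,)_{+}$ for the operation of discarding negative powers of $z$. Let $E$ be a plane bundle with Chern roots $z\pm t$. On $\PB(E\oplus\OO)$ let $\zeta$ be the sum of $z$ and the first Chern class of $\OO(1)$, so that $(\zeta-z)(\zeta+t)(\zeta-t)=0$. By the projective bundle formula, the fibre integral of $f(E\otimes\OO(1))$ is the sum of the residues in $\zeta$ of $\varphi(\zeta+t)\varphi(\zeta-t)/(\zeta-z)$. Expanding in powers of $t/\zeta$ and $z/\zeta$, we find that this sum is
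\begin{equation}\label{Psi}
\Psi(z,t)=(\varphi^{2})_{+}+t^{2}\,(\varphi\varphi''-\varphi'^{2})_{+}+O(t^{4}).
\end{equation}
Let $y\pm t$ be the Chern roots of $N$ on $\Gr:=\Gr_{2}(\CB^{4})$. We attach to each of the possible fibres $F$ a series $\Psi_{F}$, by
\[
\Psi_{B(\RB^{2})}(z):=\Psi(z,0)=\sum_{j\geq0}\sigma_{j+2}z^{j},\hspace{7mm}\Psi_{Q_{l}}(z):=\int_{\Gr}f(\tau_{\Gr})\,\Psi\big(z+(2l+1)y,t\big).
\]
Finally, for a tower of dimension $n$, we let $x$ be the first Chern class of $L$ and put
\begin{equation}\label{towerclass}
[T_{a}]:=\int_{X_{B}}f(\tau_{X_{B}})\prod_{j=1}^{r}\Psi_{F_{j}}(a_{j}x)\in\HH_{n}.
\end{equation}
This is a polynomial in $a$. By \eqref{euler} and \eqref{Psi} it equals $[X_{a}]$ whenever $a\in\ZB^{r}$.

\begin{thm}\label{formula}
Let $(T_{a})$ be a tower of dimension $q+1$. There is a class $\varepsilon\in H^{q+1}(Y;\CB)$, independent of $a$, with the following properties.
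\begin{enumerate}
\item The classes $h_{I}(V)\,\varepsilon$, for $I\subset\{3,5,\dots,M\}$, are linearly independent.
\item For every variable monomial $h_{i}h_{I}c_{J}$ of degree $d$ and height at most $M$, every cycle $Z$ of dimension $d-q$ and every $a\in\RB^{r}$,
\[
\int_{Z_{S_{a}}}h_{i}h_{I}c_{J}=\big\langle c_{i}c_{J},[T_{a}]\big\rangle\int_{Z}h_{I}(V)\wedge\varepsilon.
\]
\end{enumerate}
\end{thm}

\begin{proof}
For $a\in\ZB^{r}$ we compute $\varepsilon(T_{a})$ by applying \eqref{excess} to each ball bundle in turn. Since $L$ is $K$-equivariantly trivial over $B$, the Euler classes involved do not depend on $a$. Up to a fixed sign, $\varepsilon(T_{a})$ is therefore the product of the classes of the individual factors of $T$. The distinguished ball contributes $\pm e(V)$. Every other factor contributes a nonzero class of top degree on its own compact symmetric space, by Example \ref{hyperbolic}, Equation \eqref{borelclasses} and Equation \eqref{planesdegree}. Put $\varepsilon:=(-2\pi\sqrt{-1})^{q+1}\varepsilon(T_{0})$. The first property now follows from \eqref{dual} and \eqref{borelclasses}.

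For any real $a$, the $b$-tangent bundle of $T_{a}$ has an equivariant filtration as in \eqref{euler}. Its quotients are $V$ tensored with a line bundle, bundles of rank two, and the $b$-tangent bundles of hyperbolic balls and of $Q$. We apply Lemma \ref{leafwise} to these quotients. By \eqref{atiyah}, the last two kinds may be replaced by the ordinary tangent bundles. The tangent bundle of $B^{n}$ is the quotient of $\RB^{n,1}\otimes\OO(1)$ by a line, and $\RB^{n,1}$ is self-dual. The tangent bundle of $Q$ is a tensor product of two plane bundles, and so is self-dual up to a line bundle. Hence $h_{j}(\bT)$ and $h_{j}(V)$ have the same leafwise class for every odd $j\geq3$.

Proposition \ref{boundary} and Lemma \ref{numbers} now give
\[
\int_{Z_{S_{a}}}h_{i}h_{I}c_{J}=\int_{Z_{T_{a}}}h_{I}(V)\wedge(c_{i}c_{J})(\bT).
\]
For $a\in\ZB^{r}$ the second property follows from Proposition \ref{proportional}. The vector fields $\xi_{T_{a}}$ are affine functions of $a$. For a fixed $K$-invariant connection on $\bT$, so is the Bott connection \eqref{bottconn}. Both sides of the asserted formula are therefore polynomials in $a$, and they agree everywhere.
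\end{proof}

\section{Independent variation}\label{sc4}

Let $\fv\subset\HH$ be the graded subspace spanned by the coefficients of the nonconstant monomials in $a$ in the polynomials $[T_{a}]$, taken over all towers. Theorem \ref{formula} reduces our problem to showing that $\fv$ is large.

\begin{prop}\label{criterion}
Let $\mathcal{P}$ be a space of polynomials of weight $q+1$ in $c_{1},\dots,c_{q}$, no nonzero element of which annihilates $\fv_{q+1}$. Then in each degree, the variable monomials $h_{i}h_{I}c_{J}$ of height at most $M$ with $c_{i}c_{J}\in\mathcal{P}$ vary independently.
\end{prop}

\begin{proof}
Let $\alpha_{1},\dots,\alpha_{v}$ be these monomials in degree $d$. Each tower of dimension $q+1$ and each cycle of dimension $d-q$ give a polynomial map $a\mapsto(\int_{Z_{S_{a}}}\alpha_{j})_{j}$ into $\RB^{v}$. We claim that the partial derivatives of these maps, taken at all points, span $\RB^{v}$.

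If not, there is a nonzero linear combination $\alpha$ of the $\alpha_{j}$ whose integral is always independent of $a$. Replacing each $h_{i}h_{I}c_{J}$ in $\alpha$ by $h_{I}c_{i}c_{J}$ gives an element $\sum_{I}h_{I}P_{I}$ with $P_{I}\in\mathcal{P}$. This element is nonzero, by the observation following Equation \eqref{dalpha}. Since cycles span $H_{*}(Y;\RB)$, Theorem \ref{formula} shows that each $\langle P_{I},[T_{a}]\rangle$ is independent of $a$. So each $P_{I}$ annihilates $\fv_{q+1}$, which is a contradiction.

Choose finitely many of the families whose derivatives, at suitable points, span $\RB^{v}$. Their disjoint union, with separate parameters for each, satisfies Definition \ref{vary}.
\end{proof}

We now extract elements of $\fv$ from Equation \eqref{towerclass}. The series $\Psi_{Q_{l}}$ is a polynomial in $2l+1$. On $\Gr$, the fourth power of the first Chern class of $N$ has integral $2$, while the product of its square with the second Chern class has integral $1$. Hence $\int_{\Gr}y^{2}t^{2}=(2-4)/16=-1/8$. By \eqref{Psi}, the coefficient of $(2l+1)^{2}$ in $\Psi_{Q_{l}}$ is therefore
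\begin{equation}\label{gamma}
\sum_{j\geq0}\gamma_{j}z^{j}:=\frac{1}{2}\frac{d^{2}}{dz^{2}}\Big(\kappa\,\varphi^{2}-\frac{1}{8}(\varphi\varphi''-\varphi'^{2})\Big)_{+},\hspace{7mm}\kappa:=\int_{\Gr}f(\tau_{\Gr})\,y^{2}\in\HH_{2}.
\end{equation}

\begin{defn}
For $j\geq1$ we say that $\sigma_{j+2}$ and $\gamma_{j}$ have \textbf{order} $j$. The order of a product of such elements is the sum of the orders of its factors. Let $\fa_{k}\subset\HH$ be the ideal generated by the products of order at least $k$. Let $\fw\subset\HH$ be the ideal generated by the $w_{m}$ with $m>M$ even.
\end{defn}

From now on we set $k:=M+3$.

\begin{lemma}\label{realised}
The space $\fv$ contains the ideal $\fa_{k}+b_{1}\fa_{1}\fw$.
\end{lemma}

\begin{proof}
Let $U$ be a product of order $j\geq1$. Take one fibre for each factor of $U$, and extract the appropriate coefficient in $a$ from \eqref{towerclass}. Taking linear combinations over the integers $l$, we find that
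\begin{equation}\label{element}
U\int_{X_{B}}f(\tau_{X_{B}})\,x^{j}\in\fv
\end{equation}
for every choice of $B$ and $L$.

Adding to $B$ a factor which does not contribute to $L$ shows that $\fv$ is a module over $\HH':=\RB[w_{2},\beta_{2},\beta_{3},\dots]$. The coefficient of $b_{n}$ in $\beta_{n}$ is $n+1-2^{n}\neq0$, so $b_{1},\beta_{2},\beta_{3},\dots$ generate $\HH$. Moreover $w_{2}=b_{1}^{2}+2b_{2}$ and $\beta_{2}=b_{1}^{2}-b_{2}$, so $b_{1}^{2}\in\HH'$. Hence
\[
\HH=\HH'+b_{1}\HH'.
\]

Suppose that $j\geq k$, and take $\dim V=M+1$. Let $B$ be $B(V)\times B^{j-M-1}$ or $B(V)\times B^{j-M}$, with both factors contributing to $L$. In the first case the integral in \eqref{element} is a positive number. The first Chern class of $\tau_{X}$ is $n-1$ times the hyperplane class for $B^{n}$, and $\dim V$ times the hyperplane class for $B(V)$. So in the second case the integral is a positive multiple of $b_{1}$. Thus $U$ and $b_{1}U$ lie in $\fv$, and $\HH U\subset\fv$.

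Now let $j\geq1$ be arbitrary, let $m=\dim V$ be any even integer greater than $M$, and take $B=B(V)\times B^{n}$ with only $B^{n}$ contributing to $L$. Then \eqref{element} reads
\[
w_{m}U\cdot[z^{n-j}]\,\frac{f(z)^{n+1}}{f(2z)}\in\fv.
\]
For $n=j+1$ the last factor is $jb_{1}$. If $j\geq2$ we may also take $n=j$, when the factor is $1$. If $j=1$ we take $n=3$, when it is $2b_{1}^{2}$. In all cases $b_{1}w_{m}U$ and $b_{1}^{2}w_{m}U$ lie in $\fv$, and so $\HH b_{1}w_{m}U\subset\fv$.
\end{proof}

This is already enough for the second of our theorems.

\begin{proof}[Proof of Theorem \ref{second}]
Let $J$ be a partition of $q+1$ with at most $\ell$ parts. The factors of $\sigma_{J}$ with index at least $3$ have total order at least $q+1-2\ell\geq k$. Hence $\sigma_{J}\in\fa_{k}\subset\fv$. Suppose that $P\in\RB[c_{1},\dots,c_{\ell}]$ has weight $q+1$ and annihilates $\fv_{q+1}$. By \eqref{pairing},
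\[
P(z_{1},z_{1},\dots,z_{\ell},z_{\ell})=\big\langle P,\sigma(z_{1})\cdots\sigma(z_{\ell})\big\rangle=0.
\]
The first $\ell$ power sums in $\ell$ variables are algebraically independent, so $P=0$. We conclude by Proposition \ref{criterion}.
\end{proof}

For Theorem \ref{main} we must study the ideal of Lemma \ref{realised} more closely. Since $\sigma_{j}-2b_{j}$ is decomposable, we have $\HH=\RB[b_{1},b_{2},\sigma_{3},\sigma_{4},\dots]$. We write monomials in these generators as $b_{1}^{p}E$, where $E$ is a monomial in $b_{2},\sigma_{3},\sigma_{4},\dots$. Those with $E\neq1$ span the ideal $(b_{2},b_{3},\dots)$.

\begin{lemma}\label{algebra}
The following statements hold.
\begin{enumerate}
\item If $j\geq9$, then $b_{2}\HH_{j}\subset\fa_{1}$.
\item If $b_{1}^{p}E$ has weight at least $12k$ and $E$ has weight at least $3k$, then $b_{1}^{p}E\in\fa_{k}$.
\item We have $b_{1}^{12k}\in\fa_{k}+\fw$.
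\end{enumerate}
\end{lemma}

\begin{proof}
For the first statement we may work modulo $(\sigma_{3},\sigma_{4},\dots)\subset\fa_{1}$, that is, in $\RB[\sigma_{1},\sigma_{2}]$. There $\varphi^{2}=z^{-2}+\sigma_{1}z^{-1}+\sigma_{2}$, and $\sigma_{1}^{2}-4\sigma_{2}=-8b_{2}$. Consequently
\[
\varphi\varphi''-\varphi'^{2}=\frac{(\varphi^{2})''}{2}-\frac{((\varphi^{2})')^{2}}{2\varphi^{2}}=\frac{1}{z^{4}}+\frac{\sigma_{1}}{z^{3}}+\frac{4b_{2}}{z^{2}(1+\sigma_{1}z+\sigma_{2}z^{2})}.
\]
Write $(1+\sigma_{1}z+\sigma_{2}z^{2})^{-1}=\sum_{j}u_{j}z^{j}$. Equation \eqref{gamma} now gives $\gamma_{1}=-\frac{3}{2}b_{2}u_{5}$ and $\gamma_{2}=-3b_{2}u_{6}$. The ring $\RB[\sigma_{1},\sigma_{2}]/(u_{5},u_{6})$ is the cohomology ring of $\Gr_{2}(\CB^{6})$, which vanishes in weights greater than $8$. This proves the first statement.

For the second, write $E=b_{2}^{e}\sigma_{J}$, where all parts of $J$ are at least $3$, and let $j$ be the order of $\sigma_{J}$. We may assume that $j<k$. Since $|J|\leq3j$, our hypotheses give $e\geq k-j$ and $p+2e\geq12(k-j)$. Set aside $k-j$ copies of $b_{2}$ from $b_{1}^{p}b_{2}^{e}$. What is left has weight at least $10(k-j)$, so it is divisible by a product of $k-j$ monomials, each of weight $9$ or $10$. The first statement now gives $b_{1}^{p}b_{2}^{e}\in\fa_{1}^{k-j}$, and hence $b_{1}^{p}E\in\fa_{k}$.

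For the third, write
\[
\sigma(z)=(1+b_{1}z)^{2}+R(z),\hspace{7mm}R(z):=2b_{2}z^{2}+\sigma_{3}z^{3}+\sigma_{4}z^{4}+\cdots.
\]
For an integer $0\leq p\leq6k$, expanding $w_{2p}=[z^{2p}]\,\sigma(z)^{p}$ gives
\[
b_{1}^{12k-2p}\,w_{2p}=\sum_{0\leq2i\leq j\leq12k}\binom{p}{i}\binom{2p-2i}{j-2i}\,b_{1}^{12k-j}\,[z^{j}]R(z)^{i}.
\]
Here the binomial coefficients are read as polynomials in $p$; their product vanishes at the given integer $p$ when $j>2p$. By the second statement, the terms with $j\geq3k$ lie in $\fa_{k}$. The remaining terms form a polynomial $\Pi(p)$ of degree less than $3k$, with coefficients in $\HH_{12k}$ and with $\Pi(0)=b_{1}^{12k}$. We have $\Pi(p)\in\fa_{k}+\fw$ for every integer $p$ with $M/2<p\leq6k$. There are more than $3k$ such integers, so $\Pi(0)\in\fa_{k}+\fw$ by Lagrange interpolation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The hypothesis on $q$ says that $q+1\geq15k+9$. Let $b_{1}^{p}E$ be a monomial of weight $q+1$ with $E\neq1$. If $E$ has weight at least $3k$, then $b_{1}^{p}E\in\fa_{k}$ by Lemma \ref{algebra}(2). Otherwise $p\geq12k+10$, and we write
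\[
b_{1}^{p}E=b_{1}\cdot\big(b_{1}^{p-12k-1}E\big)\cdot b_{1}^{12k}.
\]
The middle factor is divisible either by some $\sigma_{j}$ with $j\geq3$ or by $b_{1}^{9}b_{2}$, so it lies in $\fa_{1}$ by Lemma \ref{algebra}(1). The last factor lies in $\fa_{k}+\fw$ by Lemma \ref{algebra}(3). In both cases, Lemma \ref{realised} shows that $b_{1}^{p}E\in\fv$.

Thus $\fv_{q+1}$ contains every $b_{J}$ of weight $q+1$ other than $b_{1}^{q+1}$. A symmetric function which annihilates all of these is a multiple of the elementary symmetric function of degree $q+1$. No nonzero multiple of that function is a polynomial in the power sums $c_{1},\dots,c_{q}$. Proposition \ref{criterion} therefore applies with $\mathcal{P}$ the space of all polynomials of weight $q+1$ in $c_{1},\dots,c_{q}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{converse}]
We may assume that there are variable monomials of degree $d$. Let $M$ be the greatest of their heights. If $M\geq3$ then $d\geq2q+2M$, which gives $q\geq15M+60$. If $M=1$ then $d=2q+1$, which gives $q\geq68$. Theorem \ref{main} applies in both cases, and the last assertion follows from Theorem \ref{vey}.
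\end{proof}

\begin{rmk}\label{why}
Our argument cannot do without Example \ref{planes}. Under the substitution $f(z)=\sqrt{1+z}$, all the $\sigma_{j}$ with $j\geq2$ and all the $w_{m}$ vanish. Towers whose fibres are all of the form $B(\RB^{2})$ therefore cannot detect the polynomial given by the square root of the total Chern class. The reason is that the Chern roots of a flat bundle of even rank, tensored with a line bundle, have even multiplicity. The bundle $N$ over $Q$ still supplies the Euler class needed in \eqref{excess}, but its two Chern roots are distinct.
\end{rmk}

\begin{rmk}
Let $\alpha_{1},\dots,\alpha_{v}$ be as in Theorem \ref{main} or Theorem \ref{second}. A disjoint union of $v$ suitable members of our family is a closed, transversely oriented foliated manifold on which the $\alpha_{j}$ are linearly independent. MacDonald's characteristic map for the transverse frame holonomy groupoid \cite{mac} restricts to the classical one on the unit space. The images of the $\alpha_{j}$ in the de Rham cohomology of that groupoid are therefore linearly independent as well.
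\end{rmk}

\end{document}
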